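\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{claim}[thm]{Claim}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\def\A{{\mathbb A}}
\def\C{{\mathbb C}}
\def\Q{{\mathbb Q}}
\def\Z{{\mathbb Z}}
\def\P{{\mathbb P}}
\def\QQ{\overline{\mathbb Q}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\mult}{mult}

\newenvironment{claimproof}{\par\noindent{\it Proof.}\ }{\hfill$\blacksquare$\par\medskip}

\title[Zariski dense orbits of H\'enon maps]
{Zariski dense orbit conjecture for H\'enon maps in higher dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

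\begin{document}

\begin{abstract}
We prove the Zariski dense orbit conjecture for all H\'enon maps of $\A^{2s}$,
for every $s$ and over every algebraically closed field of characteristic zero.
The starting point of the dense orbit can be taken with coordinates in $\Q$.
The main step is a linearity theorem for invariant subvarieties at infinity.
The conjecture is also proved for all regular polynomial automorphisms in dimension at most five.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $f$ be a dominant rational self-map of a variety over an algebraically closed field $k$ of characteristic zero.
A non-constant invariant rational function prevents $f$ from having a Zariski dense orbit.
The Zariski dense orbit conjecture of Zhang \cite{zh}, Amerik--Bogomolov--Rovinsky \cite{abr} and Medvedev--Scanlon \cite{ms}
predicts that there is no other obstruction (cf.\ Conjecture \ref{zdo}).
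The difficult case is that of a countable field such as $\QQ$,
where countably many invariant subvarieties could a priori contain all points.

Basic examples of automorphisms of positive entropy are the H\'enon maps of $\A^{2s}=\A^{s}\times\A^{s}$.
These are the finite compositions of maps
\[
(x,y)\longmapsto (y,\ P(y)-Ax),
\]
where $A\in\GL_{s}(k)$ and $P$ is a polynomial self-map of $\A^{s}$ of degree at least two that extends to an endomorphism of $\P^{s}$.
For $s=1$ there are no periodic curves, so every infinite orbit is dense.
For $s\geq2$ there can be invariant subvarieties of unbounded degree whose union is Zariski dense (Example \ref{ex:product}),
and comparing the growth of degrees only shows that their dimension is even.

In this paper we settle the conjecture for all of these maps, with no genericity assumption.
We find a non-empty $p$-adic open set in which \emph{every} point has a Zariski dense orbit.
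The paper is organized in the following way.

In \S\ref{sec:def}, we state the conjecture, discuss earlier results, and define regular automorphisms and H\'enon maps.

In \S\ref{sec:pre}, we prepare facts on multiplicities, degrees and $p$-adic orbits.

\S\ref{sec:lin} contains the main geometric result.
A H\'enon map induces an endomorphism $g$ of a projective space $\P^{s-1}$ at infinity.
Although $g$ may have invariant subvarieties of arbitrarily large degree,
we show that those which arise from invariant subvarieties of $\A^{2s}$ are linear, unless they lie in the critical locus.
The proof compares the degree of a certain limit cycle with its multiplicity at a point.
Periodicity forces the two numbers to be equal, and the cycle is then a cone with more than one vertex.

In \S\ref{sec:main}, we prove the conjecture for H\'enon maps (Theorem \ref{main}).
By the result of \S\ref{sec:lin}, it is enough that an orbit at infinity spans $\P^{s-1}$ linearly, and this is an open condition.

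In \S\ref{sec:low}, we prove the conjecture for all regular polynomial automorphisms of $\A^{N}$ with $N\leq5$ (Theorem \ref{low}).
We do not prove it for arbitrary regular automorphisms in dimension six or more.

\vspace{15pt}
{\bf Notation.}
\begin{itemize}
\item The letter $k$ denotes an algebraically closed field of characteristic zero. Varieties are irreducible and reduced.
\item We write $H=\P^{N}\setminus\A^{N}$. The closure of $Z\subset\A^{N}$ in $\P^{N}$ is $\overline{Z}$, and $\deg Z=\deg\overline{Z}$.
We put $\dim\emptyset=-1$.
\item The orbit of $z$ under $f$ is $\{f^{n}(z)\mid n\geq0\}$.
\item A closed subset of an affine space is a cone with vertex $c$ if it is stable under all homotheties with center $c$.
If no vertex is mentioned, the vertex is the origin.
\end{itemize}

\section{The conjecture and H\'enon maps}\label{sec:def}

\subsection{Zariski dense orbits}

\begin{conj}\label{zdo}
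Let $f\colon X\dashrightarrow X$ be a dominant rational self-map of a variety over $k$.
Suppose that every rational function $\varphi$ with $\varphi\circ f=\varphi$ is constant.
Then some point of $X(k)$ has a well-defined and Zariski dense orbit.
\end{conj}

\begin{rmk}
For uncountable $k$, the conjecture follows from the work of Amerik and Campana \cite{ac}.
Over arbitrary $k$, the known cases include
coordinatewise polynomial maps \cite{ms},
polynomial endomorphisms of $\A^{2}$ \cite{xie1},
endomorphisms of projective surfaces \cite{xie2},
and self-morphisms of semi-abelian varieties \cite{gs}.
Over $\QQ$ it is known for several classes of maps of threefolds \cite{mw,mx},
and for maps with a fixed point whose multipliers are multiplicatively independent \cite{abr}.
The last criterion applies to those H\'enon maps for which such a point can be found.
To our knowledge, the case of an arbitrary H\'enon map was open for every $s\geq2$.
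\end{rmk}

\begin{rmk}
Two of our tools have been used for this conjecture before.
Working in a $p$-adic neighborhood of a periodic point is the method of \cite{abr},
and the dynamics at infinity is central to \cite{xie1}.
\end{rmk}

\subsection{Regular automorphisms}

Let $f$ be an automorphism of $\A^{N}$ over $k$ of degree $d\geq2$, and let $d_{-}$ be the degree of $f^{-1}$.
Let $I\subset H$ and $J\subset H$ be the indeterminacy loci of $f$ and $f^{-1}$ on $\P^{N}$.

\begin{defn}
The automorphism $f$ is regular if $I\cap J=\emptyset$.
\end{defn}

\begin{prop}[Sibony {\cite[\S2]{sib}}]\label{sibony}
Let $f$ be regular. Then $f(H\setminus I)=J$, and there is an integer $s$ such that
\[
\dim J=s-1,\qquad \dim I=N-s-1,\qquad d^{s}=d_{-}^{N-s}.
\]
For $n\geq1$, the iterate $f^{n}$ is regular with the same sets $I$ and $J$.
\end{prop}

In particular $J$ is irreducible, $f$ is a morphism near $J$, and $f^{*}H=dH$ there.
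We always write $g=f|_{J}\colon J\longrightarrow J$.
Since $g^{*}\mathcal{O}(1)\simeq\mathcal{O}(d)$, the morphism $g$ is finite.

\subsection{H\'enon maps}

\begin{defn}\label{def:henon}
A H\'enon map of $\A^{2s}$ is a composition $f=h_{r}\circ\cdots\circ h_{1}$ with $r\geq1$ and
\[
h_{n}(x,y)=(y,\ P_{n}(y)-A_{n}x)\qquad(x,y\in\A^{s}).
\]
Here $A_{n}\in\GL_{s}(k)$, and $P_{n}\colon\A^{s}\longrightarrow\A^{s}$ is a polynomial map of degree $d_{n}\geq2$
whose homogeneous part $F_{n}$ of degree $d_{n}$ satisfies $F_{n}^{-1}(0)=\{0\}$.
We put $F=F_{r}\circ\cdots\circ F_{1}$.
\end{defn}

The maps $F_{n}$ are finite.
Set $\widetilde{P}_{n}(y,\tau)=\tau^{d_{n}}P_{n}(y/\tau)$.
In homogeneous coordinates $(x:y:\tau)$, the map $h_{n}$ is given by
\begin{equation}\label{homog}
\widehat{h}_{n}(x,y,\tau)=\bigl(\tau^{d_{n}-1}y,\ \widetilde{P}_{n}(y,\tau)-\tau^{d_{n}-1}A_{n}x,\ \tau^{d_{n}}\bigr),
\end{equation}
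so that $\widehat{h}_{n}(x,y,0)=(0,F_{n}(y),0)$.

\begin{rmk}\label{rmk:henon}
We have $h_{n}^{-1}(x,y)=(A_{n}^{-1}P_{n}(x)-A_{n}^{-1}y,\ x)$.
Hence $f^{-1}$ becomes a H\'enon map when $x$ and $y$ are exchanged.
By (\ref{homog}), $f$ is regular with $d=d_{-}=d_{1}\cdots d_{r}$ and
\[
I=\{y=0,\ \tau=0\},\qquad J=\{x=0,\ \tau=0\}\simeq\P^{s-1}.
\]
The map $g$ is the endomorphism of $\P^{s-1}$ defined by $F$.
Positive iterates of H\'enon maps are H\'enon maps.
\end{rmk}

\section{Preliminaries}\label{sec:pre}

We start with standard facts on multiplicities.
Let $X$ be a complex variety of dimension $n$ and $\Phi\colon X\longrightarrow\C^{n}$ a morphism.
If $t\in X$ is isolated in its fiber, the local degree $\deg_{t}\Phi$ is
the Samuel multiplicity of the ideal of $\mathcal{O}_{X,t}$ generated by the coordinates of $\Phi-\Phi(t)$.

\begin{lem}\label{mult}\
\begin{enumerate}
\item\label{m:count}
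The point $t$ has arbitrarily small Euclidean neighborhoods on which $\Phi$ is a branched covering of degree $\deg_{t}\Phi$
of a neighborhood of $\Phi(t)$.
Every fiber of this covering has at most $\deg_{t}\Phi$ points, with equality for a general fiber.
\item\label{m:assoc}
Write $\Phi=(\psi,\phi)$. Then
\[
\deg_{t}\Phi=\sum_{V}e_{V}\deg_{t}(\psi|_{V}).
\]
Here $V$ runs over the irreducible components of $\phi^{-1}(\phi(t))$ through $t$,
and $e_{V}\geq1$ is the Samuel multiplicity of $(\phi-\phi(t))$ in $\mathcal{O}_{X,V}$.
\item\label{m:lin}
Suppose that $X\subset\C^{N}$ is closed and that $\Phi$ is the restriction of a morphism on $\C^{N}$.
If the kernel of its differential at $t$ meets the tangent cone of $X$ at $t$ only in $0$, then $\deg_{t}\Phi=\mult_{t}X$.
\item\label{m:cone}
If $X\subset\C^{N}$ is closed, then $\mult_{t}X\leq\deg X$.
Equality holds if and only if $X$ is a cone with vertex $t$.
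\end{enumerate}
\end{lem}
\begin{proof}
Statement (\ref{m:assoc}) is the associativity formula \cite{lech}.
For the others, see \cite[\S\S10--11]{chi} and \cite[Chapters 3, 5, 6]{mum}.
\end{proof}

\begin{lem}\label{twovert}
Let $T\subset\C^{s}$ be a cone with two distinct vertices $c$ and $c'$.
Then $T+\C(c-c')=T$, and every point of the line through $c$ and $c'$ is a vertex of $T$.
\end{lem}
\begin{proof}
The homothety of ratio $\lambda^{-1}$ at $c$, followed by the homothety of ratio $\lambda$ at $c'$,
is the translation by $(\lambda-1)(c-c')$.
These translations generate $\C(c-c')$.
A translation preserving $T$ sends vertices to vertices.
\end{proof}

The next lemma bounds the dimension of an invariant subvariety from below in terms of its part at infinity.

\begin{lem}\label{numerical}
Let $f$ be a regular automorphism of $\A^{N}$ and $Z\subset\A^{N}$ a closed subvariety with $f(Z)=Z$.
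Put $a=\dim(\overline{Z}\cap J)+1$. Then
\[
d^{a}\leq d_{-}^{\dim Z-a}.
\]
In particular, $J\subset\overline{Z}$ implies $Z=\A^{N}$.
\end{lem}
\begin{proof}
We may assume $a\geq1$. Let $Y$ be a component of $\overline{Z}\cap J$ of dimension $a-1$, and put $l=\dim Z-a$.
The set $\overline{Z}\cap H$ has pure dimension $\dim Z-1$.
So we can successively choose forms $Q_{1},\dots,Q_{l}$ vanishing on $Y$ such that
$\overline{Z}\cap H\cap\{Q_{1}=\cdots=Q_{l}=0\}$ has dimension $a-1$.
Every component of $\overline{Z}\cap\{Q_{1}=\cdots=Q_{l}=0\}$ then has dimension $a$ and meets $\A^{N}$.
Let $V$ be a component containing $Y$, and let $V_{n}$ be the closure of $f^{n}(V\cap\A^{N})$.

The affine part of $V_{n}$ is a component of $Z\cap\{Q_{1}\circ f^{-n}=\cdots=Q_{l}\circ f^{-n}=0\}$,
where the $Q_{i}$ are dehomogenized. B\'ezout's inequality gives
\begin{equation}\label{upper}
\deg V_{n}\leq d_{-}^{nl}\,\deg Z\,\prod_{i}\deg Q_{i}.
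\end{equation}

Let $V_{n}'$ be the normalization of $V_{n}$ and $H_{n}$ the pull-back of $H$ to it.
Take a prime divisor $E\subset V_{0}'$ over $Y$.
The map $f^{n}$ induces a birational map $\phi\colon V_{0}'\dashrightarrow V_{n}'$.
It is a morphism near $E$, where $\phi^{*}H_{n}=d^{n}H_{0}$.
It is finite on $E$ because $g$ is finite.
Hence $E_{n}=\phi(E)$ is a divisor and $\phi$ is an isomorphism at the generic point of $E$.
It follows that $H_{n}-d^{n}E_{n}$ is effective. As $H_{n}$ is ample,
\[
\deg V_{n}=(H_{n}^{a})\geq d^{n}(H_{n}^{a-1}\cdot E_{n})=d^{na}(H_{0}^{a-1}\cdot E)\geq d^{na}.
\]
Comparing with (\ref{upper}) as $n\to\infty$, we get $d^{a}\leq d_{-}^{l}$.
The last assertion follows from $d^{s}=d_{-}^{N-s}$.
\end{proof}

\begin{prop}\label{padic}
Let $f$ be a regular automorphism of $\A^{N}$ over $k$.
Suppose that there are a smooth point $q$ of $J$ and an integer $n_{0}\geq1$ such that $g^{n_{0}}$ fixes $q$ and is \'etale at $q$.
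Then there is a finitely generated field $K\subset k$ over which $f$ is defined, with an embedding $K\subset\Q_{p}$,
such that the following holds after $f$ is replaced by a positive iterate.
There is an open subset $B\subset J(\Q_{p})$, Zariski dense in $J$, such that:
\begin{enumerate}
\item\label{p:etale} $g(B)=B$, and $g$ is \'etale at every point of $B$.
\item\label{p:sml} Let $y\in B$, and let $Y\subset J_{\QQ_{p}}$ be closed.
If $g^{n}(y)\in Y$ for infinitely many $n\geq0$, then $g^{n}(y)\in Y$ for all $n\geq0$.
\item\label{p:limit} For every non-empty open set $B'\subset B$, there is a non-empty open set $\Omega\subset\A^{N}(\Q_{p})$
with the following property.
For each $z\in\Omega$, the Zariski closure over $\QQ_{p}$ of the orbit of $z$
has an $f$-periodic irreducible component $Z$ with $\overline{Z}\cap B'\neq\emptyset$.
\end{enumerate}
\end{prop}
\begin{proof}
We may assume $n_{0}=1$. Put $e=\dim J$.
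Take coordinates $t_{1},\dots,t_{N}$ centered at $q$ on an affine chart of $\P^{N}$,
such that $H=\{t_{N}=0\}$ and $t_{1},\dots,t_{e}$ are local parameters of $J$ at $q$.
Choose a finitely generated subring $R\subset k$ over which the original map and all these data are defined, and such that:
\begin{itemize}
\item $f$ is given at $q$ by quotients of polynomials over $R$ whose denominators have constant term $1$;
\item $J$ has a model over $R$ on which $(t_{1},\dots,t_{e})$ is \'etale along $q$;
\item the Jacobian determinant of $g$ at $q$ is a unit of $R$.
\end{itemize}
By Cassels' embedding theorem \cite{cas}, $R$ embeds in $\Z_{p}$ for some prime $p\geq3$. Let $K$ be its fraction field.

Let $\mathcal{B}\subset\P^{N}(\Q_{p})$ be the ball $(p\Z_{p})^{N}$ in our chart, and let $B=\mathcal{B}\cap J(\Q_{p})$.
On $\mathcal{B}$, the map $f$ is given by power series over $\Z_{p}$ without constant terms.
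So it maps $\mathcal{B}$ into itself and preserves congruences modulo powers of $p$.
Moreover $|t_{N}\circ f|\leq|t_{N}|^{d}$.
By Hensel's lemma, $(t_{1},\dots,t_{e})$ identifies $B$ isometrically with $(p\Z_{p})^{e}$,
the other coordinates being power series over $\Z_{p}$ in these.
In particular $B$ is Zariski dense in $J$.
The linear part of $g$ belongs to $\GL_{e}(\Z_{p})$.
Thus $g$ is an isometry of $B$ onto itself with unit Jacobian, and (\ref{p:etale}) holds.

Replace $f$ by an iterate so that the linear part of $g$ is the identity modulo $p$.
Then $\phi(u)=p^{-1}g(pu)$ belongs to $\Z_{p}\langle u_{1},\dots,u_{e}\rangle^{e}$ and is congruent to $u$ modulo $p$.
By the interpolation theorem of Bell and Poonen \cite{bell,poo},
there is $\Phi\in\Z_{p}\langle u,n\rangle^{e}$ with $\Phi(u,n)=\phi^{n}(u)$ for all integers $n\geq0$.
Hence, for a polynomial $Q$ in $t_{1},\dots,t_{N}$, the function $n\mapsto Q(g^{n}(y))$ is given by a power series convergent on $\Z_{p}$.
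Such a series is zero or has finitely many zeros in $\Z_{p}$. This proves (\ref{p:sml}).

For (\ref{p:limit}), take $y_{0}\in B'$ and $M\geq1$ such that
every point of $B$ congruent to $y_{0}$ modulo $p^{M}$ lies in $B'$. Put
\[
\Omega=\{z\in\mathcal{B}\setminus H\mid z\equiv y_{0}\bmod p^{M}\},
\]
and let $z\in\Omega$.
The numbers $t_{N}(f^{n}(z))$ are non-zero and tend to $0$.
So the orbit of $z$ is infinite and its accumulation points lie in $H$.
By compactness of $\mathcal{B}$, each accumulation point is the image of an accumulation point under $f$.
Therefore they all lie in $J$.

The isometry $g$ permutes the finitely many classes of $B$ modulo $p^{M}$.
Hence $f^{n}(z)\equiv g^{n}(y_{0})\equiv y_{0}\bmod p^{M}$ for infinitely many $n$,
and the orbit has an accumulation point $y\in B'$.
Let $X$ be the Zariski closure of the orbit in $\A^{N}_{\QQ_{p}}$.
Then $y\in\overline{Z}$ for some component $Z$ of $X$, and $\dim Z>0$ since $y\in H$.
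As $X=f(X)\cup\{z\}$, the map $f$ permutes the positive dimensional components of $X$. So $Z$ is periodic.
\end{proof}

\begin{lem}\label{span}
Let $g$ be an endomorphism of $\P^{s-1}$ defined by forms of degree $d\geq2$.
The points whose orbit is contained in no hyperplane form a non-empty Zariski open set.
\end{lem}
\begin{proof}
Let $\Lambda(y)$ be the linear span of the orbit of $y$.
The set $O$ where $\dim\Lambda(y)$ is maximal is defined by the non-vanishing of minors.
It is therefore open, and $\Lambda$ is a morphism from $O$ to a Grassmannian.
Since $\Lambda(g(y))\subset\Lambda(y)$, we have $\Lambda\circ g=\Lambda$ on $O\cap g^{-1}(O)$.
Composition with the finite map $g$ multiplies the degree of the polar divisor of a rational function by $d$.
So $g$-invariant rational functions are constant, and hence $\Lambda$ is constant.
Its value contains $O$, so it is $\P^{s-1}$.
\end{proof}

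\section{Invariant subvarieties at infinity}\label{sec:lin}

The ground field in this section is $\C$. Our goal is the following theorem.

\begin{thm}\label{linear}
Let $f$ be a H\'enon map of $\A^{2s}$ and $Z\subset\A^{2s}$ a closed subvariety of positive dimension with $f(Z)=Z$.
Let $U_{0}\subset\C^{s}$ be the affine cone over $\overline{Z}\cap J\subset\P^{s-1}$.
\begin{enumerate}
\item\label{l:dim} The dimension of $Z$ is even, and $U_{0}$ has pure dimension $\frac{1}{2}\dim Z$.
The map $F$ sends each irreducible component of $U_{0}$ onto an irreducible component of $U_{0}$.
\item\label{l:lin} Let $W$ be an irreducible component of $U_{0}$ such that $F(W)=W$ and $F\colon\C^{s}\longrightarrow\C^{s}$ is \'etale at some point of $W$.
Then $W$ is a linear subspace.
\end{enumerate}
\end{thm}

\subsection{Asymptotic cones}

Extend $h_{n},P_{n},A_{n},F_{n},d_{n}$ to all $n\in\Z$ with period $r$.
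Define $Z_{n}$ by $Z_{0}=Z$ and $Z_{n}=h_{n}(Z_{n-1})$. This sequence also has period $r$.
Let $\widehat{Z}_{n}\subset\C^{s}\times\C^{s}\times\C$ be the affine cone over $\overline{Z}_{n}$, with coordinates $(x,y,\tau)$. Put
\begin{gather*}
C_{n}=\{(x,y)\mid(x,y,0)\in\widehat{Z}_{n}\},\\
S_{n}=\{x\mid(x,0)\in C_{n}\},\qquad U_{n}=\{y\mid(0,y)\in C_{n}\}.
\end{gather*}
These are cones, and $C_{n}$ has pure dimension $\dim Z$.

\begin{lem}\label{product}
We have $\dim Z=2a$ for an integer $a\geq1$, and all $S_{n}$ and $U_{n}$ have pure dimension $a$.
Every irreducible component of $C_{n}$ is a product $S\times U$ of irreducible components of $S_{n}$ and $U_{n}$.
Moreover $F_{n}(U_{n-1})\subset U_{n}$.
\end{lem}
\begin{proof}
The map $\widehat{h}_{n}$ sends $\widehat{Z}_{n-1}$ into $\widehat{Z}_{n}$.
Setting $\tau=0$, and arguing in the same way with $h_{n}^{-1}$, we get
\begin{align*}
(x,y)\in C_{n-1}&\ \Longrightarrow\ F_{n}(y)\in U_{n},\\
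(x,y)\in C_{n}&\ \Longrightarrow\ A_{n}^{-1}F_{n}(x)\in S_{n-1}.
\end{align*}
As $F_{n}$ is finite, $\dim U_{n-1}\leq\dim U_{n}$ and $\dim S_{n}\leq\dim S_{n-1}$.
By periodicity, $a=\dim U_{n}$ and $b=\dim S_{n}$ do not depend on $n$. We also have
\begin{equation}\label{incl}
C_{n}\subset F_{n}^{-1}(A_{n}S_{n-1})\times F_{n+1}^{-1}(U_{n+1}),
\end{equation}
so $\dim Z\leq a+b$.
Since $d=d_{-}$, Lemma \ref{numerical} for $f$ and $f^{-1}$ gives $2a\leq\dim Z$ and $2b\leq\dim Z$.
Thus $a=b$ and $\dim Z=2a$.

Now both sides of (\ref{incl}) have dimension $2a$.
So every component of $C_{n}$ is a component of the right hand side,
that is, a product $S\times U$ of two irreducible cones of dimension $a$.
Both cones contain $0$.
Hence $S_{n}$ is the union of the cones $S$ that occur, and $U_{n}$ is the union of the cones $U$.
\end{proof}

\subsection{Proof of Theorem \ref{linear}}

\begin{proof}[Proof of Theorem \ref{linear}]
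Part (\ref{l:dim}) follows from Lemma \ref{product} and the finiteness of $F$. We prove (\ref{l:lin}).

\medskip
{\bf Step 1.} {\it A periodic sequence of integers.}\quad
Put $W_{0}=W$ and $W_{n}=F_{n}(W_{n-1})$ for $1\leq n\leq r$.
Then $W_{n}$ is a component of $U_{n}$ and $W_{r}=W_{0}$.
By the chain rule, $F_{n}$ is \'etale at a general point of $W_{n-1}$.
Write the cycle of the divisor $\{\tau=0\}$ on $\widehat{Z}_{n}$ as $\sum e_{n}(S,U)[S\times U]$, and define
\[
m_{n}=\sum_{S}e_{n}(S,W_{n})\deg S.
\]
These are positive integers with $m_{r}=m_{0}$.
Fix a linear map $\rho\colon\C^{s}\longrightarrow\C^{a}$ whose kernel meets each of the finitely many cones $S_{n}$, $U_{n}$ only in $0$.
It is finite on all of them.

\medskip
{\bf Step 2.} {\it An intermediate degeneration.}\quad
Fix $n$ with $1\leq n\leq r$, and write $\delta=d_{n}$.
Factor $\widehat{h}_{n}=\alpha\circ\beta$, where
\begin{align*}
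\beta(x,y,\tau)&=\bigl(y,\ \widetilde{P}_{n}(y,\tau)-\tau^{\delta-1}A_{n}x,\ \tau\bigr),\\
\alpha(u,v,\tau)&=\bigl(\tau^{\delta-1}u,\ v,\ \tau^{\delta}\bigr).
\end{align*}
Both maps are injective on each hyperplane $\{\tau=\tau_{0}\}$ with $\tau_{0}\neq0$.
Let $\mathcal{T}$ be the Zariski closure of $\beta(\widehat{Z}_{n-1})$.
It is a variety of dimension $2a+1$ with coordinates $(u,v,\tau)$, and $\alpha(\mathcal{T})\subset\widehat{Z}_{n}$. Put
\[
\xi(u,v,\tau)=A_{n}^{-1}\bigl(\widetilde{P}_{n}(u,\tau)-v\bigr),
\qquad\text{so that}\qquad\xi\circ\beta=\tau^{\delta-1}x.
\]
The composite of $\beta$ with the map $(\xi,\tau^{\delta-1}u,\tau^{\delta})$ is multiplication by $\tau^{\delta-1}$.
Hence that map sends $\mathcal{T}$ into the cone $\widehat{Z}_{n-1}$.
Applying it and $\alpha$ to points with $\tau=0$, we obtain
\begin{equation}\label{central}
(u,v,0)\in\mathcal{T}\ \Longrightarrow\ v\in U_{n}\ \text{ and }\ F_{n}(u)\in v+A_{n}S_{n-1}.
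\end{equation}

Let $w\in W_{n}$ be general, in the following sense:
\begin{itemize}
\item $w\neq0$, and $w$ lies on no other component of $U_{n}$;
\item $\rho|_{W_{n}}$ is \'etale at $w$;
\item $F_{n}$ is \'etale at every point of $W_{n-1}\cap F_{n}^{-1}(w)$.
\end{itemize}
Consider the fiber of $(\rho v,\tau)\colon\mathcal{T}\longrightarrow\C^{a+1}$ over $(\rho w,0)$.
By (\ref{central}), the coordinate $v$ takes finitely many values on it, and its dimension is at most $a$.
It is cut out by $a+1$ equations, so each of its components has dimension $a$.
Let $T_{i}\times\{(w,0)\}$ be the components on which $v=w$, where $T_{i}\subset\C^{s}$.
Let $e_{i}$ be their multiplicities in the sense of Lemma \ref{mult}(\ref{m:assoc}).
There is at least one $T_{i}$, because $\beta(0,c,0)=(c,w,0)$ for $c\in W_{n-1}\cap F_{n}^{-1}(w)$.

\medskip
{\bf Step 3.} {\it Degree and multiplicity.}

\begin{claim}\label{cl:deg}
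We have $\sum_{i}e_{i}\deg T_{i}\leq m_{n}$.
\end{claim}
\begin{claimproof}
Choose a general linear map $\rho'\colon\C^{s}\longrightarrow\C^{a}$ and a general point $b\in\C^{a}$.
Then $\Ker\rho'\cap S_{n}=\{0\}$, and $\rho'^{-1}(b)$ meets each $T_{i}$ transversally in $\deg T_{i}$ points.
By Lemma \ref{mult}(\ref{m:assoc}), the local degrees of $(\rho'u,\rho v,\tau)$ on $\mathcal{T}$
at the corresponding points $(u,w,0)$ add up to $\sum e_{i}\deg T_{i}$.
So, over a general point $(b',b'',\tau_{0})$ close to $(b,\rho w,0)$,
there are $\sum e_{i}\deg T_{i}$ distinct points of $\mathcal{T}$ with $u$ bounded and $v$ close to $w$.

Since $\tau_{0}\neq0$, their images under $\alpha$ are distinct.
Since $\delta\geq2$, these images are close to $(0,w,0)$.
They all lie in the fiber of
\[
\Psi=(\rho'x,\rho y,\tau)\colon\widehat{Z}_{n}\longrightarrow\C^{2a+1}
\]
over $(\tau_{0}^{\delta-1}b',b'',\tau_{0}^{\delta})$.
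By Lemma \ref{mult}(\ref{m:count}), their number is at most $\deg_{(0,w,0)}\Psi$.
The components of $C_{n}$ through $(0,w)$ are those of the form $S\times W_{n}$.
Therefore Lemma \ref{mult}(\ref{m:assoc})--(\ref{m:cone}) gives
\[
\deg_{(0,w,0)}\Psi=\sum_{S}e_{n}(S,W_{n})\,\deg_{0}(\rho'|_{S})\,\deg_{w}(\rho|_{W_{n}})=m_{n},
\]
as required.
\end{claimproof}

\begin{claim}\label{cl:mult}
For every $c\in W_{n-1}\cap F_{n}^{-1}(w)$, we have $m_{n-1}\leq\sum_{i}e_{i}\mult_{c}T_{i}$.
\end{claim}
\begin{claimproof}
Consider the map
\[
\Psi'=(\rho x,\ \rho v\circ\beta,\ \tau)\colon\widehat{Z}_{n-1}\longrightarrow\C^{2a+1}.
\]
On $\{\tau=0\}$ it equals $(\rho x,\rho F_{n}(y),0)$, which is finite on $C_{n-1}$.
We apply Lemma \ref{mult}(\ref{m:assoc}) and keep only the components $S\times W_{n-1}$. This gives
\[
\deg_{(0,c,0)}\Psi'\geq\sum_{S}e_{n-1}(S,W_{n-1})\deg S=m_{n-1}.
\]
So, over a general point $(b',b'',\tau_{0})$ close to $(0,\rho w,0)$,
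there are at least $m_{n-1}$ points of $\widehat{Z}_{n-1}$ close to $(0,c,0)$.
Their images under $\beta$ are distinct and close to $(c,w,0)$.
They all lie in the fiber of
\[
\Theta=(\rho\xi,\rho v,\tau)\colon\mathcal{T}\longrightarrow\C^{2a+1}
\]
over $(\tau_{0}^{\delta-1}b',b'',\tau_{0})$.

By (\ref{central}), the map $\Theta$ has finite fibers on $\{\tau=0\}$.
Put $\xi_{w}(u)=\xi(u,w,0)=A_{n}^{-1}(F_{n}(u)-w)$.
Lemma \ref{mult}(\ref{m:count}) and (\ref{m:assoc}) show that
\[
m_{n-1}\leq\deg_{(c,w,0)}\Theta=\sum_{T_{i}\ni c}e_{i}\deg_{c}(\rho\circ\xi_{w}|_{T_{i}}).
\]
The map $\xi_{w}\colon\C^{s}\longrightarrow\C^{s}$ is \'etale at $c$.
It sends $c$ to $0$ and $T_{i}$ into the cone $S_{n-1}$.
Hence its differential embeds the tangent cone of $T_{i}$ at $c$ into $S_{n-1}$, which meets $\Ker\rho$ only in $0$.
By Lemma \ref{mult}(\ref{m:lin}), $\deg_{c}(\rho\circ\xi_{w}|_{T_{i}})=\mult_{c}T_{i}$.
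\end{claimproof}

{\bf Step 4.} {\it The case of equality.}\quad
The two claims and Lemma \ref{mult}(\ref{m:cone}) give
\begin{equation}\label{chain}
m_{n-1}\leq\sum_{i}e_{i}\mult_{c}T_{i}\leq\sum_{i}e_{i}\deg T_{i}\leq m_{n}.
\end{equation}
Thus $m_{0}\leq m_{1}\leq\cdots\leq m_{r}=m_{0}$.
So equality holds throughout (\ref{chain}), for every $n$, every general $w$, and every $c\in W_{n-1}\cap F_{n}^{-1}(w)$.
By Lemma \ref{mult}(\ref{m:cone}), each $T_{i}$ is a cone with vertex $c$, for every such $c$.

Fix one $T=T_{i}$ and one $c$. We have $c\neq0$ because $w\neq0$.
Let $\zeta\neq1$ be a $\delta$-th root of unity.
Since $W_{n-1}$ is a cone and $F_{n}$ is homogeneous of degree $\delta$,
the point $\zeta c$ also belongs to $W_{n-1}\cap F_{n}^{-1}(w)$.
So $c$ and $\zeta c$ are both vertices of $T$.
By Lemma \ref{twovert}, the origin is a vertex of $T$ as well.

Therefore $F_{n}(T)$ is an irreducible closed cone of dimension $a$.
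By (\ref{central}), it equals $w+A_{n}S$ for some component $S$ of $S_{n-1}$.
Then $A_{n}S$ is a cone with the two vertices $0$ and $-w$.
By Lemma \ref{twovert} again, $w$ belongs to
\[
L(S)=\{w'\in\C^{s}\mid A_{n}S+\C w'=A_{n}S\}.
\]
The set $L(S)$ is a linear subspace contained in $A_{n}S$, so its dimension is at most $a$.
There are finitely many $S$, and $w$ is any general point of the $a$-dimensional variety $W_{n}$.
Hence $W_{n}=L(S)$ for some $S$.
Taking $n=r$, we conclude that $W$ is linear.
\end{proof}

\section{Dense orbits of H\'enon maps}\label{sec:main}

We can now prove our main theorem.

\begin{thm}\label{main}
Let $s\geq1$ and let $f$ be a H\'enon map of $\A^{2s}$ over $k$.
Then there are a finitely generated field $K\subset k$ over which $f$ is defined, an embedding $K\subset\Q_{p}$,
and a non-empty open set $\Omega\subset\A^{2s}(\Q_{p})$ such that every point of $\Omega$ has a Zariski dense orbit.

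In particular, the points of $\A^{2s}(\Q)$ whose orbit is Zariski dense in $\A^{2s}_{k}$ form a Zariski dense set,
and Conjecture \ref{zdo} holds for $f$.
\end{thm}

\subsection{Proof of Theorem \ref{main}}

\begin{proof}[Proof of Theorem \ref{main}]
We first check the hypothesis of Proposition \ref{padic}. It is trivial if $s=1$.
If $s\geq2$, every non-invertible endomorphism of $\P^{s-1}_{\C}$ of positive degree has a repelling periodic point,
by Briend and Duval \cite{bd}.
The corresponding iterate is \'etale at this point.
The point is an isolated fixed point of that iterate, so it is algebraic over the field generated by the coefficients.
Embedding a field of definition of $g$ into $\C$, we obtain the required point $q\in J(k)$.

A point with a dense orbit under an iterate of $f$ has a dense orbit under $f$.
So we may replace $f$ by an iterate and take $K\subset\Q_{p}$ and $B$ as in Proposition \ref{padic}. Let
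\[
B'=\{y\in B\mid\text{the $g$-orbit of $y$ is contained in no hyperplane}\}.
\]
By Lemma \ref{span} and the Zariski density of $B$, this is a non-empty open subset of $B$.
Let $\Omega$ be given by Proposition \ref{padic}(\ref{p:limit}), and let $z\in\Omega$.
The closure of the orbit of $z$ has a component $Z$ such that $f^{m}(Z)=Z$ for some $m\geq1$
and $\overline{Z}$ contains a point $y\in B'$.

Fix an isomorphism $\QQ_{p}\simeq\C$ and apply Theorem \ref{linear}(\ref{l:dim}) to $f^{m}$ and $Z$.
The map $F^{m}$ acts on the finite set of components of $U_{0}$.
Hence there are integers $j\geq0$, $l\geq1$ and a component $W$ of $U_{0}$ such that
\[
g^{mj}(y)\in\P(W),\qquad F^{ml}(W)=W.
\]
By Proposition \ref{padic}(\ref{p:etale}), $g^{ml}$ is \'etale at $g^{mj}(y)$.
Since the characteristic is zero, the homogeneous map $F^{ml}$ is \'etale at the non-zero vectors over this point.
Theorem \ref{linear}(\ref{l:lin}), applied to $f^{ml}$, shows that $W$ is a linear subspace.

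We have $g^{mj+mln}(y)\in\P(W)$ for all $n\geq0$.
By Proposition \ref{padic}(\ref{p:sml}), the whole $g$-orbit of $y$ lies in $\P(W)$.
As $y\in B'$, we get $W=\C^{s}$.
Therefore $\dim Z=2\dim W=2s$, and the orbit of $z$ is Zariski dense.

Finally, $\Omega\cap\A^{2s}(\Q)$ is dense in $\Omega$ and hence Zariski dense.
The orbits of its points lie in $\A^{2s}(K)$.
Zariski density of a set of $K$-points is unaffected by extension of the ground field, so these orbits are dense in $\A^{2s}_{k}$.
\end{proof}

\subsection{Examples}

\begin{ex}
Let $s\geq2$. Let $V\in k[y_{1},\dots,y_{s}]$ be a polynomial of degree at least three
whose leading form defines a smooth hypersurface in $\P^{s-1}$.
Then the symplectic map $(x,y)\mapsto(y,\nabla V(y)-x)$ is a H\'enon map.
So Theorem \ref{main} applies to every composition of such maps.
\end{ex}

\begin{ex}\label{ex:product}
Let $h(x,y)=(y,y^{2}-x)$ on $\A^{2}$.
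The product of $s$ copies of $h$ is a H\'enon map of $\A^{2s}$ with $F(y)=(y_{1}^{2},\dots,y_{s}^{2})$.

For $s=2$, the graphs of the iterates $h^{n}$ are invariant surfaces.
Their degrees are unbounded and their union is Zariski dense.
Thus Theorem \ref{main} cannot be proved by bounding the degrees of all invariant subvarieties.

For $s=3$, the cones $y_{1}^{i}y_{2}^{j}=y_{3}^{i+j}$, with $i,j$ coprime and positive, are $F$-invariant.
They are not linear and do not lie in the critical locus.
By Theorem \ref{linear}, none of them is a component of $U_{0}$ for an invariant subvariety of $\A^{6}$.
\end{ex}

\section{Regular automorphisms in low dimension}\label{sec:low}

When $J$ is a point or a curve, no linearity theorem is needed.

\begin{thm}\label{low}
Let $f$ be a regular automorphism of $\A^{N}$ over $k$ with $\dim I\leq1$ or $\dim J\leq1$.
Then some point of $\A^{N}(\Q)$ has a Zariski dense orbit.
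In particular, Conjecture \ref{zdo} holds for every regular automorphism of $\A^{N}$ with $N\leq5$.
\end{thm}
\begin{proof}
The last assertion follows from the first, since $\dim I+\dim J=N-2$.

Suppose that the $f^{-1}$-orbit of a point $z$ is dense. Then its $f$-orbit is infinite.
The union of the positive dimensional components of the closure of the $f$-orbit is stable under $f$ and $f^{-1}$,
and it contains some $f^{n}(z)$.
So it contains the $f^{-1}$-orbit of $z$, and the $f$-orbit is dense as well.
We may therefore exchange $f$ and $f^{-1}$ and assume $\dim J\leq1$.

If $J$ is a point, the hypothesis of Proposition \ref{padic} is trivial, and we put $B'=B=J$.
Suppose that $J$ is a curve.
Then $g$ induces an endomorphism of degree $d\geq2$ of its normalization, which is rational or elliptic.
Over $\C$, such an endomorphism has infinitely many repelling periodic points.
So Proposition \ref{padic} applies here too. Replace $f$ by the iterate given there.
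Let $B'$ be the complement in $B$ of the finite set of fixed points of $g$.
By Proposition \ref{padic}(\ref{p:sml}), a point of $B$ with finite orbit is fixed.
In both cases, then, every point of $B'$ has a Zariski dense orbit in $J$ under every positive iterate of $g$.

Take $\Omega$ as in Proposition \ref{padic}(\ref{p:limit}), and let $z\in\Omega\cap\A^{N}(\Q)$.
The closure of the orbit of $z$ has a component $Z$ with $f^{m}(Z)=Z$ for some $m\geq1$ and $\overline{Z}\cap B'\neq\emptyset$.
The closed set $\overline{Z}\cap J$ is stable under $g^{m}$ and meets $B'$, so it is equal to $J$.
By Lemma \ref{numerical}, $Z=\A^{N}$.
\end{proof}

\end{document}
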